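\documentclass{amsart}
\usepackage{amssymb, enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}
\def\Tor{\operatorname{Tor}}
\def\fraka{\mathfrak{a}}
\def\frakb{\mathfrak{b}}
\def\frakm{\mathfrak{m}}
\def\frakn{\mathfrak{n}}
\def\frakp{\mathfrak{p}}
\def\calL{\mathcal{L}}
\def\calM{\mathcal{M}}
\def\calO{\mathcal{O}}
\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\phi{\varphi}
\def\epsilon{\varepsilon}
\def\bar{\overline}
\def\tilde{\widetilde}

\begin{document}
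\title[Flag varieties and pure subrings of regular rings]{When is the coordinate ring of a flag variety\\ a pure subring of a regular ring?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/P$ be a flag variety over a field of characteristic $p>0$. We prove that a homogeneous coordinate ring of $X$ is a pure subring of a regular ring if and only if $X$ is a product of projective spaces and, when $p=2$, quadrics of odd dimension. The regular ring is arbitrary, and the embedding is not assumed to be graded, finite, separable, or liftable to characteristic zero.

The proof rests on a dichotomy for graded Gorenstein isolated singularities that are pure subrings of regular rings: either every finitely generated graded module has a Frobenius pullback of finite projective dimension, or there is an exceptional module, which imitates the canonical module and its Frobenius trace. We show that the second alternative does not arise for flag varieties.
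\end{abstract}
\maketitle

\section{Introduction}

A \emph{flag variety} over a field $K$ is a quotient $X=G/P$, where $G$ is a split semisimple group, which we take to be simply connected, and $P\ne G$ is a smooth parabolic subgroup. By a \emph{homogeneous coordinate ring} of $X$ we mean the ring
\[
\bigoplus_{i\ge0}H^0(X,\calL^i)
\]
for an ample line bundle $\calL$. The basic examples are quadric hypersurfaces and the Pl\"ucker rings of Grassmannians.

In characteristic zero, a Pl\"ucker ring is a direct summand of a polynomial ring, being the invariant ring of a linearly reductive group. Hochster, Jeffries, Pandey, and Singh~\cite{HJPS} showed that in positive characteristic the embeddings supplied by classical invariant theory are rarely pure, and they left open whether a different embedding could be. The difficulty is that these rings, like all coordinate rings of flag varieties, are strongly $F$-regular, so the usual consequences of purity do not exclude them. We determine the answer for every flag variety, in every positive characteristic, and for arbitrary regular overrings:

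\begin{theorem}
\label{theorem:main}
Let $X$ be a flag variety over a field of characteristic $p>0$, and let $A$ be a homogeneous coordinate ring of $X$. The following are equivalent:
\begin{enumerate}[\quad\rm(1)]
\item The ring $A$ is a pure subring of a regular ring.
\item The ring $A$ is a direct summand of a polynomial ring.
\item The variety $X$ is a product in which each factor is a projective space or, if $p=2$, a smooth quadric of odd dimension.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{corollary:main}
Over an algebraically closed field of characteristic $p>0$:
\begin{enumerate}[\quad\rm(a)]
\item The Pl\"ucker ring of a Grassmannian other than a projective space is not a pure subring of any regular ring.
\item The coordinate ring of a smooth quadric in $n\ge3$ variables is a pure subring of a regular ring if and only if $n\le4$, or $p=2$ and $n$ is odd.
\item A homogeneous coordinate ring of a smooth del Pezzo surface is a pure subring of a regular ring if and only if the surface has degree at least $6$.
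\item A flag variety is the image of a complete toric variety if and only if it is as in Theorem~\ref{theorem:main}\,(3).
\end{enumerate}
\end{corollary}

Over the complex numbers, quadrics in five variables, or in an even number $n\ge4$ of variables, are direct summands of regular rings; Mallory~\cite[\S4]{Mallory} raises the question of positive characteristic that is settled by (b). He also proves the complex analogue of~(c), where the bound is $5$.

Earlier obstructions that are specific to positive characteristic concern either a particular embedding, as in~\cite{HJPS}, or liftings to characteristic zero. Jeffries and Singh~\cite{JS} determine when determinantal and Pfaffian rings over the $p$-adic integers are direct summands of polynomial rings. Achinger, Witaszek, and Zdanowicz~\cite[Theorem~6.4.5 and Remark~6.4.6]{AWZ} show that the flag varieties whose Frobenius lifts modulo $p^2$ are products of projective spaces, and deduce the characteristic zero analogue of (d); Kawakami and Takamatsu~\cite{KT} classify Frobenius liftable isolated complete intersections of dimension at least three. An embedding in characteristic $p$ need not lift, however, and the quadrics in characteristic two show that purity does not imply Frobenius liftability.

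We extract from the regular ring a finiteness property that no longer mentions it. Let $F^e$ denote base change along the $e$-th power of Frobenius.

\begin{theorem}
\label{theorem:bounded}
Let $R$ be an $\NN$-graded Gorenstein domain, finitely generated over an algebraically closed field $R_0$ of positive characteristic, with homogeneous maximal ideal $\frakm$. Suppose $R$ is a pure subring of a regular ring. Then there is an integer $j\ge1$ such that, for each finitely generated $R$-module $Q$, the integers $h$ admitting a surjection
\[
\Hom_R(F^eQ,R)\longrightarrow(R/\frakm^j)^h
\]
are bounded independently of $e$.
\end{theorem}

We use this to construct free resolutions over the perfect closure of $R$, one degree at a time. The construction can be obstructed only by a module of the following kind. Let $\omega$ be the graded canonical module of $R$, and let $\iota=-a(R)$ be the degree of its generator.

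\begin{definition}
\label{definition:exceptional}
A finitely generated graded $R$-module $N$, whose associated primes all have the same positive dimension, is \emph{exceptional} if
\begin{enumerate}[\quad\rm(i)]
\item $N$ vanishes in degrees less than $\iota$,
\item there is no nonzero $R$-linear map $N\to\omega$ of degree zero, and
\item for infinitely many $q=p^e$, there is a nonzero $R$-linear map $N^{1/q}\to N$ of degree zero.
\end{enumerate}
A graded module is \emph{invariant} if it is isomorphic, as a graded module, to its twist by each degree-preserving $R_0$-algebra automorphism of $R$.
\end{definition}

\begin{theorem}
\label{theorem:dichotomy}
Let $R$ be as in Theorem~\ref{theorem:bounded}, and suppose it has an isolated singularity. Then at least one of the following holds:
\begin{enumerate}[\quad\rm(1)]
\item For each finitely generated graded $R$-module $Q$, the module $F^eQ$ has finite projective dimension for $e\gg0$.
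\item After an extension of the base field, $R$ has an invariant exceptional module.
\end{enumerate}
\end{theorem}

Condition (1) is a graded form of Shimomoto's $F$-coherence~\cite{Shimomoto}. It fails for the toric ring $K[x_1,x_2,y_1,y_2]/(x_1y_1+x_2y_2)$ by Lemma~\ref{lemma:numerical}, so (2) cannot be omitted. We do not classify exceptional modules in general, and so do not obtain a description of all pure subrings of regular rings. For flag varieties we pass to the Cox ring, where a highest weight argument rules out invariant exceptional modules.

Theorem~\ref{theorem:bounded} is proved in \S\ref{sec:pure}, and Theorem~\ref{theorem:dichotomy} in \S\S\ref{sec:summands}--\ref{sec:resolutions}. Cox rings are treated in \S\ref{sec:cox}, and Theorem~\ref{theorem:main} and its corollary are proved in \S\ref{sec:purity}.

\subsection*{Notation:}

Regular rings are Noetherian. The letter $q$, with or without decoration, denotes a power of $p$. Modules are graded by real numbers. We write $M^{1/q}$ for the Frobenius pushforward of $M$; it is an $R^{1/q}$-module, and $\deg m^{1/q}=(\deg m)/q$. We set $R_\infty=\bigcup_qR^{1/q}$.

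The Frobenius trace $\kappa_q\colon\omega^{1/q}\to\omega$ has degree zero, and we abbreviate $\kappa_q(w^{1/q})$ to $\kappa_q(w)$. Setting $M^\vee=\Hom_R(M,\omega)$, duality for the Frobenius map gives a natural graded isomorphism
\begin{equation}
\label{equation:duality}
(M^\vee)^{1/q}\ \cong\ (M^{1/q})^\vee,\qquad u^{1/q}\longmapsto\kappa_q\circ u^{1/q}.
\end{equation}

\section{Pure subrings of regular rings}
\label{sec:pure}

Let $R$ be an $\NN$-graded ring of dimension $d\ge1$, finitely generated over an algebraically closed field $R_0=K$ of characteristic $p$. A \emph{minimal embedding} of $R$ is a $K$-algebra homomorphism
\[
R\longrightarrow S=K[[y_1,\dots,y_n]]
\]
such that the support of $H^d_\frakm(S)$ consists precisely of the maximal ideal $\frakn$ of $S$.

\begin{lemma}
\label{lemma:minimal}
Let $A$ be an $\NN$-graded ring of dimension $d\ge1$, finitely generated over a perfect field $A_0=k$ of characteristic $p$. If $A$ is a pure subring of a regular ring, then $A\otimes_kK$ has a minimal embedding for some algebraically closed field $K\supseteq k$.
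\end{lemma}

\begin{proof}
If $A\to S$ is pure, then $H^d_\frakm(S)=H^d_\frakm(A)\otimes_AS$ is nonzero. Localize $S$ at a minimal prime of its support, and complete. Since $k$ is perfect, it is contained in a coefficient field. Replace this field by its algebraic closure.
\end{proof}

A ring as in Theorem~\ref{theorem:bounded} is strongly $F$-regular, and remains so after such a field extension. The conclusion of Theorem~\ref{theorem:bounded}, and condition (1) of Theorem~\ref{theorem:dichotomy}, descend along field extensions. We therefore assume, through the end of \S\ref{sec:resolutions}, that
\begin{equation}
\label{equation:setup}
\text{$R$ is Gorenstein, strongly $F$-regular, and has a minimal embedding $R\to S$.}
\end{equation}
In particular $\iota>0$, and $E=H^d_\frakm(R)$ is the injective hull of $R/\frakm$.

The kernel of $E\to E\otimes_RS=H^d_\frakm(S)$ is a proper submodule stable under Frobenius, so it is zero by~\cite{Smith}. By Matlis duality, the completion $\widehat R$ is a direct summand of $S$. Moreover, a local cohomology module of $S$ supported at $\frakn$ is injective with finite-dimensional socle, by Huneke and Sharp~\cite{HS}. Thus, writing $E_S$ for the injective hull of $S/\frakn$, one has
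\[
E\otimes_RS\ \cong\ E_S^{\,r}\qquad\text{for some }r\ge1.
\]

\begin{proof}[Proof of Theorem~\ref{theorem:bounded}]
Let $\eta$ generate the socle of $E$, and set $E_j=(0:_E\frakm^j)$. Choose $c$ such that $\frakn^c$ annihilates $\eta\otimes1$ in $E\otimes_RS$. As $E$ is the union of the $E_j$, we may fix $j$ such that this already holds in $E_j\otimes_RS$.

The Matlis dual of a surjection as in the theorem is an injection $E_j^h\to F^eQ\otimes_RE$. Since $\widehat R\to S$ splits, the $h$ copies of $\eta$ give $K$-linearly independent elements of
\[
F^eQ\otimes_RE\otimes_RS\ \cong\ F^e(Q\otimes_RS)\otimes_SE_S^{\,r},
\]
and these are annihilated by $\frakn^c$. Set $W=\Hom_S(Q\otimes_RS,S)$. The Frobenius map of $S$ is flat, so the Matlis dual over $S$ of the displayed module is $(F^eW)^r$. As $F^eW$ and $W$ have the same number of minimal generators,
\[
h\ \le\ r\cdot\dim_K(W/\frakn W)\cdot\dim_K(S/\frakn^c).\qedhere
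\]
\end{proof}

We need one further consequence of~\eqref{equation:setup}. For graded direct summands of polynomial rings, it is due to Smith and Van den Bergh~\cite[Proposition~3.1.6]{SVdB}.

\begin{lemma}
\label{lemma:ffrt}
Up to isomorphism and shift, only finitely many indecomposable graded modules are direct summands of the modules $R^{1/q}$.
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_d$ be a homogeneous system of parameters for $R$, and choose $c$ such that $\frakn^c$ annihilates $[1/z_1\cdots z_d]\in H^d_\frakm(S)$. Let $\phi\colon S\to M$ be an $\widehat R$-linear surjection onto a maximal Cohen-Macaulay module. For $s\in\frakn^c$, the class $[\phi(s)/z_1\cdots z_d]$ vanishes, so $\phi(s)\in(z_1,\dots,z_d)M$. Hence $M$ is generated by at most $\dim_KS/\frakn^c$ elements.

Indecomposable graded modules have indecomposable completions, and are determined by these up to shift~\cite{AR}. The module $\widehat R^{1/q}$ is a summand of $S^{1/q}$, which is a finite free $S$-module. Its indecomposable summands have local endomorphism rings, so each is a summand of $S$, as is any finite direct sum of pairwise nonisomorphic ones. The first paragraph bounds their number.
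\end{proof}

\section{Frobenius summands}
\label{sec:summands}

Let $\calM$ be a set of representatives for the modules in Lemma~\ref{lemma:ffrt}. For $M\in\calM$, the degrees of homogeneous injections $M\to R^{1/q}$ are bounded below, since $R^{1/q}$ is nonnegatively graded. We shift each $M$ so that
\begin{equation}
\label{equation:normalize}
\inf\{\deg\alpha\ |\ \alpha\colon M\to R^{1/q}\text{ is a homogeneous split injection, for some }q\}\ =\ 0.
\end{equation}
Note that $R\in\calM$ has its usual grading.

\begin{lemma}
\label{lemma:normalize}
With this normalization:
\begin{enumerate}[\quad\rm(1)]
\item Each $M\in\calM$ satisfies $M_{<0}=0$ and $H^d_\frakm(M)_{\ge0}=0$.
\item For $M\in\calM$, the module $M^{1/q}$ is a direct sum of modules $M'(-\tau)$ with $M'\in\calM$ and $\tau\ge0$.
\item For $q\gg0$, each summand in (2) with $\tau=0$ satisfies $M'=R$ or $M'_0=0$.
\item Let $C$ be a complex of finite graded free $R$-modules. If $H_i(C\otimes R_\infty)$ vanishes in degrees less than $t$, then so does $H_i(C\otimes M^{1/q})$, for all $M\in\calM$ and all $q$.
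\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) follows from~\eqref{equation:normalize} and the corresponding facts for $R^{1/q}$. For (2), compose a split injection $M'\to M^{1/q}$ of degree $\tau$ with $\alpha^{1/q}$, for $\alpha$ as in~\eqref{equation:normalize}. This gives $\tau+(\deg\alpha)/q\ge0$, and $\deg\alpha$ can be arbitrarily small. Likewise, $\alpha^{1/q}$ embeds $H_i(C\otimes M^{1/q})$ in $H_i(C\otimes R_\infty)$ with an arbitrarily small change of degree, which proves (4).

For (3), let $V_q$ be the space of $m\in M_0$ such that every $R$-linear map $M^{1/q}\to R$ sends $m^{1/q}$ into $\frakm$. These finite-dimensional spaces decrease with $q$. Their intersection is zero, since $R$ is strongly $F$-regular and $M$ is torsion-free. Hence $V_q=0$ for $q\gg0$, and then a basis of $[M^{1/q}]_0$ generates a free summand. A complementary summand vanishes in degree zero.
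\end{proof}

Let $L$ be the direct sum of those $M\in\calM$ with $M_0=0$. The next result is where exceptional modules enter.

\begin{proposition}
\label{proposition:annihilate}
Suppose $R$ has an isolated singularity, and has no invariant exceptional module. Then there exist $q_0$ and $k$ with the following property. If $C$ is a complex of finite graded free $R$-modules such that $H_j(C\otimes R_\infty)$ vanishes in negative degrees, then
\[
(\frakm^k)^{1/q}\cdot H_j(C\otimes L^{1/q_0q})_0\ =\ 0\qquad\text{for each }q.
\]
\end{proposition}

\begin{proof}
Call an element of $L^\vee$ \emph{negative} if it is a sum of maps $L\to\omega$, each of which factors through a homogeneous map $L\to M$ of negative degree, with $M\in\calM$. Let $N$ be the quotient of $L^\vee$ by the submodule of negative elements. Taking $M=R$ shows that $N$ vanishes in degrees less than $\iota$.

Let $N^{(i)}$ be the largest submodule of $N$ of dimension at most $i$. For $1\le i\le d$, the associated primes of $N^{(i)}/N^{(i-1)}$ have dimension $i$. This module is invariant, since twisting by a graded automorphism of $R$ permutes $\calM$ and preserves $L$. It has no nonzero map of degree zero to $\omega$: for $i<d$ it is torsion, and for $i=d$ such a map is an element of $[L^{\vee\vee}]_0=L_0=0$. As it is not exceptional, it must fail condition (iii). We may thus fix $q_1$ such that each map $N^{1/q_1}\to N$ of degree zero takes $(N^{(i)})^{1/q_1}$ into $N^{(i-1)}$, for $1\le i\le d$. Set $q_0=q_1^d$.

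Let $\alpha\colon L\to L^{1/q_1}$ have degree zero. If $\nu\colon L\to M$ has negative degree, then by Lemma~\ref{lemma:normalize}\,(2) the components of $\nu^{1/q_1}\circ\alpha$ are maps of negative degree from $L$ to modules in $\calM$. Hence, via~\eqref{equation:duality}, the dual of $\alpha$ induces a map $N^{1/q_1}\to N$ of degree zero. Consider composites
\begin{equation}
\label{equation:beta}
\beta=\alpha_d^{1/q_1^{d-1}}\circ\dots\circ\alpha_2^{1/q_1}\circ\alpha_1\colon\ L\longrightarrow L^{1/q_0}
\end{equation}
of $d$ such maps. The dual of $\beta$ sends $N^{1/q_0}$ into $N^{(0)}$. Choosing $k_1$ with $\frakm^{k_1}N^{(0)}=0$, we see that $r\phi\beta$ is negative for all $r\in\frakm^{k_1}$ and $\phi\in(L^{1/q_0})^\vee$.

Now fix $C$, $j$, and $q$, and consider the additive functor $T(M)=H_j(C\otimes M^{1/q})$. By Lemma~\ref{lemma:normalize}\,(4), the modules $T(M^{1/q'})$ with $M\in\calM$ vanish in negative degrees. In particular, $T(\phi)$ kills $T(L)_0$ whenever $\phi\in L^\vee$ is negative. In a decomposition of $L^{1/q_1}$ as in Lemma~\ref{lemma:normalize}\,(2), the summands with $\tau=0$ are summands of $L$, and those with $\tau>0$ do not contribute to $T(L^{1/q_1q'})_0$. Applying this $d$ times shows that $T(L^{1/q_0})_0$ is spanned by the images of $T(L)_0$ under maps $T(\beta)$, with $\beta$ as in~\eqref{equation:beta}. Consequently
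\[
T(r\phi)\ \text{ kills }\ T(L^{1/q_0})_0\qquad\text{for all }r\in\frakm^{k_1}\text{ and }\phi\in(L^{1/q_0})^\vee.
\]

Lastly, the maximal Cohen-Macaulay module $L^{1/q_0}$ is locally free away from $\frakm$. So there exists $k_2$ such that multiplication by any element of $\frakm^{k_2}$ on $L^{1/q_0}$ factors through a finite free module. As $\omega$ is free, $k=k_1+k_2$ has the required property.
\end{proof}

\section{Resolutions over the perfect closure}
\label{sec:resolutions}

Theorem~\ref{theorem:dichotomy} follows from Lemma~\ref{lemma:minimal} and the next result.

\begin{theorem}
\label{theorem:finite}
Let $R$ be as in~\eqref{equation:setup}. Suppose $R$ has an isolated singularity, and has no invariant exceptional module. Then, for each finitely generated graded $R$-module $Q$, the module $F^eQ$ has finite projective dimension for $e\gg0$.
\end{theorem}

We keep these hypotheses for the rest of the section. A bounded complex of finite graded free $R_\infty$-modules is defined over some $R^{1/q}$. After applying a power of the Frobenius automorphism of $R_\infty$, which only rescales degrees, it is defined over $R$.

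Since $R_\infty$ has elements of arbitrarily small positive degree, a module may vanish in degrees up to $t$ and yet have nonzero elements in degrees approaching $t$. We say that a graded module \emph{begins after} $t$ if it vanishes in degrees less than $t+\epsilon$, for some $\epsilon>0$.

\subsection{Passing a critical degree}

\begin{lemma}
\label{lemma:open}
Let $C$ be a bounded complex of finite graded free $R_\infty$-modules. Suppose that $H_j(C)$ vanishes in degrees less than $t$, that $H_i(C)$ begins after $t$ for each $i>j$, and that $C_{j+d}$ is generated in degrees at most $t$. Then $V=H_j(C)_t$ has finite dimension over $K$, and $H_j(C)/R_\infty V$ begins after $t$.
\end{lemma}

\begin{proof}
We may assume that $t=0$ and that the complex is extended from a complex over $R$, which we now denote by $C$. By Lemma~\ref{lemma:normalize}\,(4), there exists $\epsilon>0$ such that $H_i(C\otimes L^{1/q})$ vanishes in degrees less than $\epsilon$, for all $i>j$ and all $q$.

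Take $q_0$ and $k$ as in Proposition~\ref{proposition:annihilate}, and a homogeneous system of parameters $z=z_1,\dots,z_d$ in $\frakm^k$. Choose $q$ such that
\[
\sigma=\frac1q\sum_i\deg z_i\ <\ \epsilon,
\]
and set $D=C\otimes L^{1/q_0q}$. We claim that $H_j(D)_0=0$. The sequence $z^{1/q}$ is regular on the terms of $D$, so there is a spectral sequence of Koszul homology modules
\[
E^2_{a,b}=H_a(z^{1/q};H_b(D))\ \Longrightarrow\ H_{a+b}(D/z^{1/q}D).
\]
As $z^{1/q}$ annihilates $H_j(D)_0$, the component of $E^2_{d,j}$ of degree $\sigma$ is $H_j(D)_0$. No differential enters this position. The differentials leaving it have targets with $b>j$, and these vanish in degree $\sigma<\epsilon$. Thus $H_j(D)_0$ is a subquotient of the component of degree $\sigma$ of
\[
C_{j+d}\otimes\big(L^{1/q_0}/zL^{1/q_0}\big)^{1/q}.
\]
The module $L^{1/q_0}/zL^{1/q_0}$ embeds in $H^d_\frakm(L^{1/q_0})$ by a map that lowers degrees by $q\sigma$, so by Lemma~\ref{lemma:normalize}\,(1) it is concentrated in degrees less than $q\sigma$. Since $C_{j+d}$ is generated in degrees at most $0$, the displayed module vanishes in degree $\sigma$. This proves the claim.

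Set $q'=q_0q$ and $V'=H_j(C\otimes R^{1/q'})_0$, a space of finite dimension. For a graded $R^{1/q'}$-module $W$, let $T(W)$ be the cokernel of the natural map
\[
V'\otimes_KW\longrightarrow H_j(C\otimes_RW).
\]
Choose $q''$ such that Lemma~\ref{lemma:normalize}\,(3) holds for each $M\in\calM$. Then $M^{1/q'q''}$ is, as an $R^{1/q'}$-module, a direct sum of copies of $R^{1/q'}$, of summands of $L^{1/q'}$, and of modules $M'^{1/q'}(-\tau)$ with $M'\in\calM$ and $\tau>0$. On each of these, $T$ vanishes in degrees at most $0$. The finitely many modules $T(M^{1/q'q''})$ are finitely generated, so they all vanish in degrees less than some $\epsilon'>0$.

By Lemma~\ref{lemma:normalize}\,(2), the ring $R_\infty$ is a union of $R^{1/q'q''}$-modules that are direct sums of modules $M^{1/q'q''}(-\tau)$ with $\tau\ge0$. Hence
\[
T(R_\infty)=H_j(C\otimes R_\infty)/R_\infty V'
\]
vanishes in degrees less than $\epsilon'$. In particular $V=V'$, and the lemma follows.
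\end{proof}

\subsection{Partial resolutions}

By a \emph{kernel} we mean the kernel $Z$ of a degree-preserving map of finite graded free $R_\infty$-modules. For $t\in\RR\cup\{\infty\}$, a \emph{$t$-resolution} of $Z$ is a complex
\[
0\longrightarrow P_h\longrightarrow\cdots\longrightarrow P_0\longrightarrow Z\longrightarrow0
\]
that is exact in degrees less than $t$, where each $P_i$ is a finite graded free $R_\infty$-module generated in degrees less than $t$, and the maps $P_{i+1}\to P_i$ have entries in the homogeneous maximal ideal $\frakm_\infty$. The last two conditions can always be arranged, by discarding generators of degree at least $t$ and then splitting off trivial complexes. So if $Z$ has a $t$-resolution, it has a $t'$-resolution for each $t'<t$. For $t\ll0$, one may take all $P_i$ to be zero.

The bound on $h$ below is a truncated form of the finiteness of Tor dimension over perfect rings, compare~\cite{AH}.

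\begin{lemma}
\label{lemma:bounds}
In a $t$-resolution of a kernel $Z$, one has $P_i=0$ for $i>d$, and the rank of $P_0$ is bounded independently of $t$.
\end{lemma}

\begin{proof}
Let $z$ be a homogeneous system of parameters for $R$. For $q\gg0$, the entries of the maps $P_{i+1}\to P_i$ lie in the ideal generated by the regular sequence $z^{1/q}$. Tensoring with the Koszul complex shows that $P_i/z^{1/q}P_i$ agrees with $H_i(z^{1/q};Z)$ in degrees less than $t$. Hence $P_i=0$ for $i>d$.

For the second assertion, we may assume that $Z=\Hom_R(Q',R_\infty)$ for a finitely generated graded $R$-module $Q'$. Let $j$ be as in Theorem~\ref{theorem:bounded}. For $q=p^e\gg0$, the $t$-resolution is defined over $R^{1/q}$. As $R^{1/q}\to R_\infty$ is pure, we obtain a complex
\[
P_1'\longrightarrow P_0'\longrightarrow\Hom_R(Q',R^{1/q})\longrightarrow0
\]
that is exact in degrees less than $t$, with $P_i'$ free over $R^{1/q}$. For $q\gg0$, the submodule $(\frakm^j)^{1/q}P_0'$ contains the image of $P_1'$, as well as all elements of $P_0'$ of degree at least $t$. It follows that
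\[
\Hom_R(Q',R^{1/q})\ \cong\ \Hom_R(F^eQ',R)^{1/q}
\]
surjects onto $P_0'/(\frakm^j)^{1/q}P_0'$. Theorem~\ref{theorem:bounded} bounds the rank of $P_0'$ in terms of $Q'$.
\end{proof}

\begin{lemma}
\label{lemma:closed}
Let $t^*\in\RR\cup\{\infty\}$. If a kernel $Z$ has a $t$-resolution for each $t<t^*$, then it has a $t^*$-resolution.
\end{lemma}

\begin{proof}
The given resolutions have bounded length, and we induct on a bound $h$ for it. The case $h=-1$, where all $P_i$ are zero, is immediate.

For a $t$-resolution, $P_0/\frakm_\infty P_0$ is the part of $Z/\frakm_\infty Z$ in degrees less than $t$. By Lemma~\ref{lemma:bounds}, the part in degrees less than $t^*$ therefore has finite dimension. Lift a homogeneous basis to obtain a map $P\to Z$, with $P$ finite free. For $t$ sufficiently close to $t^*$, this lifts to a map $P\to P_0$, which is an isomorphism by Nakayama's lemma. Thus $\ker(P\to Z)$ is a kernel having $t$-resolutions of length at most $h-1$ for all $t<t^*$. By induction it has a $t^*$-resolution, and we splice this with $P\to Z$.
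\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:finite}]
Let $C_1\to C_0$ be a finite graded free presentation of $Q\otimes R_\infty$, with kernel $Z$. Suppose $Z$ has a $t$-resolution $P_\bullet$ with $t$ finite. We show that it has a $(t+\epsilon)$-resolution for some $\epsilon>0$.

Setting $C_{i+2}=P_i$ gives a bounded complex $C$ such that $H_i(C)$ vanishes in degrees less than $t$ for $i\ge1$, and $C_i$ is generated in degrees at most $t$ for $i\ge2$. If each $H_i(C)$ with $i\ge1$ begins after $t$, we are done. Otherwise let $j\ge1$ be the largest index for which this fails. By Lemma~\ref{lemma:open}, the space $V=H_j(C)_t$ has finite dimension. Form a complex $C'$ by adding the summand $V\otimes_KR_\infty$ to $C_{j+1}$, mapping a basis of $V$ to cycles that represent it. There is an exact sequence
\[
0\to H_{j+1}(C)\to H_{j+1}(C')\to V\otimes_KR_\infty\to H_j(C)\to H_j(C')\to0,
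\]
and the remaining homology is unchanged. By Lemma~\ref{lemma:open}, the module $H_j(C')$ begins after $t$. The module $H_{j+1}(C')$ vanishes in degrees at most $t$, so the same lemma, applied to $C'$ and $j+1$, shows that it also begins after $t$. Replacing $C$ by $C'$ thus lowers $j$, and after finitely many steps we obtain the required resolution.

Combining this with Lemma~\ref{lemma:closed}, the kernel $Z$ has an $\infty$-resolution, so $Q\otimes R_\infty$ has a finite free resolution. For $q=p^e\gg0$ this resolution is defined over $R^{1/q}$, where it remains exact by purity. It resolves $Q\otimes R^{1/q}\cong(F^eQ)^{1/q}$.
\end{proof}

\section{Cox rings of flag varieties}
\label{sec:cox}

Let $X=G/P$ be a flag variety over an algebraically closed field $K$ of characteristic $p$, and let $B$ be a Borel subgroup of $G$. No purity is assumed in this section. The Picard group of $X$ has a basis of fundamental weights $\varpi_1,\dots,\varpi_s$, and the \emph{Cox ring} of $X$ is
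\[
R=\bigoplus_{\lambda\in\NN^s}H^0(X,\calL_\lambda).
\]
It is a finitely generated unique factorization domain~\cite{EKW}, and its canonical module $\omega=\bigoplus_\lambda H^0(X,\omega_X\otimes\calL_\lambda)$ is free~\cite{HK}. Let $x_i\in H^0(X,\calL_{\varpi_i})$ be a $B$-eigenvector. It is a prime element, and defines a Schubert divisor $D_i$.

\subsection{Preliminaries}

Give $H^0(X,\calL_\lambda)$ the degree $\langle\lambda,2\rho^\vee\rangle$, where $2\rho^\vee$ is the sum of the positive coroots, and set $d_i=\deg x_i$. The anticanonical weight of $X$ is the sum of the positive roots outside the Levi subgroup of $P$. So $\iota$ is twice the sum of their heights, and
\begin{equation}
\label{equation:iota}
\iota\ \text{ strictly decreases when $P$ is enlarged.}
\end{equation}

The group $\Gamma=G\times\GG_m^s$ acts on $R$ preserving degrees. The variety $\Spec R$ is the image of the total space of $\bigoplus_i\calL_{\varpi_i}^{-1}$, on which the $\Gamma$-orbits are indexed by the subsets $J$ of $\{1,\dots,s\}$. Hence the $\Gamma$-stable primes of $R$ are the ideals
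\[
\frakp_J=\bigoplus_{\lambda\notin\NN^J}H^0(X,\calL_\lambda).
\]
One has $\frakp_\emptyset=\frakm$. For $J\neq\emptyset$, the ring $R/\frakp_J$ is the Cox ring of a flag variety $G/P_J$ with $P\subseteq P_J$, graded by the same rule. The subgroup $B\times\GG_m^s$ acts transitively on $\Spec R[1/x_1\cdots x_s]$. Its eigenvectors in the fraction field of $R$ are therefore scalar multiples of Laurent monomials in the $x_i$, and distinct monomials have distinct characters.

The rings $R$ and $R/x_iR$ are strongly $F$-regular. Indeed, they have the form $\bigoplus_{\lambda\in\NN^s}H^0(Y,\calL_\lambda)$ for $Y=X$ and $Y=D_i$, see~\cite[Chapter~3]{BK}, and $Y$ is globally $F$-regular by~\cite{LRT}. Given a nonzero $c\in H^0(Y,\calL_\lambda)$, a splitting of the corresponding map $\calO_Y\to F^e_*\calL_\lambda$ with $e\gg0$ induces a linear map on the ring that sends $c^{1/q}$ to $1$. Similarly, $R/(x_1\cdots x_s)$ is $F$-pure, because $X$ is Frobenius split compatibly with its Schubert varieties~\cite[Theorem~2.2.5]{BK}.

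For $k\in\NN^s$, write $x^k=x_1^{k_1}\cdots x_s^{k_s}$.

\begin{lemma}
\label{lemma:trace}
Given $b$, there is a constant $c$ such that the following holds for all $q\gg0$. Let $w\in\omega\smallsetminus x_i\omega$ be homogeneous of degree at most $b$, let $k\in\NN^s$, and let $r_i$ be the remainder of $k_i$ modulo $q$. Then $\kappa_q(x^kwR)$ contains a nonzero homogeneous element of degree at most
\[
\iota+\frac{\deg x^k-r_id_i+c}{q}.
\]
\end{lemma}

\begin{proof}
For a nonzero homogeneous element $f$, the Frobenius trace of $R/fR$ is induced by $\kappa_q(f^{q-1}\,\cdot\,)$ on $\omega/f\omega$. The facts above thus give
\[
\kappa_q\big((x_1\cdots x_s)^{q-1}\omega\big)=\omega\ \text{ for all }q,\qquad\text{and}\qquad\kappa_{q_0}(x_i^{q_0-1}wR)=\omega\ \text{ for }q_0\gg0.
\]
A single $q_0$ works for all $i$ and $w$ as in the statement, since in each degree the elements $w$ for which the second equality fails form a subspace that decreases with $q_0$.

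Set $k_i'=\lfloor k_i/q_0\rfloor$, and $k_l'=\lceil k_l/q_0\rceil$ for $l\ne i$. Then $x^k$ divides $x^{q_0k'}x_i^{q_0-1}$, so $\kappa_{q_0}(x^kwR)$ contains $x^{k'}\omega$. Applying $\kappa_{q/q_0}$, it follows that $\kappa_q(x^kwR)$ contains $x^{k''}\omega$, where $k''_l=\lfloor k'_lq_0/q\rfloor$. Now $k''_i=(k_i-r_i)/q$, while $k''_l\le(k_l+q_0)/q$ for $l\ne i$. Take $c=q_0\sum_ld_l$.
\end{proof}

\begin{lemma}
\label{lemma:eigenvectors}
Let $\tilde B$ be a group acting on $R$ through a surjection onto $B\times\GG_m^s$, and acting compatibly on a finitely generated graded $R$-module $M$. Write each homogeneous $\tilde B$-eigenvector $u\in M^\vee$ as $x^ku_0$, where $u_0$ is not divisible by any $x_i$. Then $\deg u_0$ takes only finitely many values.
\end{lemma}

\begin{proof}
Choose eigenvectors $u_1,\dots,u_m$ that form a basis, over the fraction field of $R$, for the span of all eigenvectors. If $u=\sum f_lu_l$ is an eigenvector, then each nonzero $f_l$ is an eigenvector, hence a scalar multiple of a Laurent monomial. When $f_l$ and $f_{l'}$ are nonzero, the character of $f_l/f_{l'}$ is determined by $l$ and $l'$, and therefore so is the monomial. Thus, up to multiplication by a Laurent monomial, $u$ lies in one of finitely many $K$-vector spaces of finite dimension. On such a space, the degree and the orders of vanishing along the $x_i$ take finitely many values.
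\end{proof}

\subsection{The absence of invariant exceptional modules}

\begin{theorem}
\label{theorem:cox}
The Cox ring of a flag variety, graded as above, has no invariant exceptional module.
\end{theorem}

\begin{proof}
Suppose $N$ is such a module. Let $\tilde\Gamma$ be the group of pairs $(\gamma,\theta)$, where $\gamma\in\Gamma$ and $\theta$ is a degree-preserving $\gamma$-semilinear automorphism of $N$. This is a linear algebraic group: it is closed in $\Gamma\times\operatorname{GL}(N_{\le m})$, where $m$ bounds the degrees of the generators and relations of $N$. It acts rationally on $N$, and surjects onto $\Gamma$ since $N$ is invariant. Choose a Borel subgroup $\tilde B$ of $\tilde\Gamma$ that maps onto $B\times\GG_m^s$.

Let $q$ be large and as in Definition~\ref{definition:exceptional}\,(iii). The maps $N^{1/q}\to N$ of degree zero form a nonzero vector space of finite dimension. With scalars acting through the source, this is a rational representation of $\tilde B$, so it contains an eigenvector $\psi$ by the Lie--Kolchin theorem. Let $N'$ be the image of $\psi$, and $\frakp$ an associated prime of $N'$. Then $\frakp\ne\frakm$ is a minimal prime of $N$, and it is $\Gamma$-stable since $\Gamma$ is connected. Hence $\bar R=R/\frakp$ is again a Cox ring; write $\bar\omega$, $\bar\iota$, and $\bar\kappa_q$ for the corresponding objects.

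The module $\Hom_R(N',\bar\omega)$ is nonzero, so it contains a homogeneous $\tilde B$-eigenvector $v$. Its degree $\mu$ lies in a set $\Sigma$ that is a finite union of cosets of $\ZZ$ in $\RR$, and depends only on $N$. By condition (i),
\begin{equation}
\label{equation:image}
\text{the image of }\ v\psi\colon N^{1/q}\to\bar\omega\ \text{ vanishes in degrees less than }\iota+\mu.
\end{equation}

The map $v\psi$ is nonzero, but it kills $(\frakp^jN)^{1/q}$ as soon as $\frakp^jN_\frakp=0$. Let $j$ be largest such that it does not kill $(\frakp^jN)^{1/q}$, and set $M=\frakp^jN/\frakp^{j+1}N$. There are only finitely many possibilities for $\frakp$ and $M$ as $q$ varies. By~\eqref{equation:duality} for $\bar R$, the induced map $M^{1/q}\to\bar\omega$ equals $\bar\kappa_q\circ u^{1/q}$, for a $\tilde B$-eigenvector $u\colon M\to\bar\omega$ of degree $q\mu$.

Write $u=x^ku_0$ as in Lemma~\ref{lemma:eigenvectors}, applied to $\bar R$. Then $\deg u_0=q\mu-\deg x^k$ is bounded independently of $q$. For each $i$, the map $u_0$ sends some member of a fixed homogeneous generating set of $M$ to an element $w\notin x_i\bar\omega$, and $w$ has bounded degree. The image of $v\psi$ contains $\bar\kappa_q(x^kw\bar R)$. Comparing Lemma~\ref{lemma:trace} with~\eqref{equation:image} gives
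\[
0\ \le\ r_id_i\ \le\ q(\bar\iota-\iota)+c',
\]
where $r_i$ is the remainder of $k_i$ modulo $q$, and $c'$ is independent of $q$. Since $q$ is large, \eqref{equation:iota} forces $\frakp=0$. Hence $M=N$, and the $r_i$ are bounded.

The nonzero map $x^ru_0\colon N\to\omega$ therefore has bounded degree. This degree equals
\[
q\Big(\mu-\sum_id_i\lfloor k_i/q\rfloor\Big),
\]
which lies in $q\Sigma$. As $\Sigma$ is discrete and $q$ is large, the degree is zero, contradicting (ii).
\end{proof}

\section{The purity of coordinate rings}
\label{sec:purity}

We first show that purity does not depend on the choice of line bundles.

\begin{lemma}
\label{lemma:multisection}
Let $X$ be a smooth, geometrically connected projective variety of dimension $n\ge1$ over a field. Suppose a homogeneous coordinate ring $A$ of $X$ is a pure subring of a regular ring. Then, for any line bundles $\calL_1,\dots,\calL_s$ on $X$, the ring
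\[
\bigoplus_{\lambda\in\ZZ^s}H^0(X,\calL_1^{\lambda_1}\otimes\dots\otimes\calL_s^{\lambda_s})
\]
is a direct summand of a regular ring.
\end{lemma}

\begin{proof}
Let $A\to S$ be pure with $S$ regular. The socle $H^n(X,\omega_X)$ of $H^{n+1}_\frakm(\omega_A)$ injects into $H^{n+1}_\frakm(\omega_A)\otimes_AS$. Localizing at a prime where it survives, we may assume that $S$ is local and that this injectivity still holds. Let $V=\Spec S\smallsetminus V(\frakm S)$, and let $g\colon V\to X$ be the induced affine morphism. The injection reads
\[
H^n(X,\omega_X)\longrightarrow H^n(X,\omega_X\otimes g_*\calO_V),
\]
so $\calO_X\to g_*\calO_V$ splits by Serre duality. Since $S$ is a regular local ring, each $g^*\calL_i$ is trivial, and $H^0(V,\calO_V)=S_f$ for some $f$. The ring in question is thus a direct summand of $S_f[t_1^{\pm1},\dots,t_s^{\pm1}]$.
\end{proof}

The following uses the Hilbert series argument of Peskine and Szpiro~\cite{PS}.

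\begin{lemma}
\label{lemma:numerical}
Let $R$ be an $\NN$-graded domain, finitely generated over an algebraically closed field $R_0$, that satisfies condition (1) of Theorem~\ref{theorem:dichotomy}.
\begin{enumerate}[\quad\rm(1)]
\item If $\fraka$ and $\frakb$ are homogeneous ideals whose sum is $\frakm$-primary, then
\[
\dim R/\fraka+\dim R/\frakb\ \le\ \dim R.
\]
\item If $R$ is generated in degree one, then its multiplicity is a power of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $R/\fraka^{[q]}$ has a finite graded free resolution, its Hilbert series is $f(t)H_R(t)$ for some $f\in\ZZ[t]$, and $f$ vanishes at $t=1$ to order $\dim R-\dim R/\fraka$. In (1), the series $f(t)H_{R/\frakb}(t)$ is the alternating sum of the Hilbert series of the finite length modules $\Tor_i^R(R/\fraka^{[q]},R/\frakb)$. So it has no pole at $t=1$, which is the assertion.

For (2), the same formula shows that the multiplicity of $R$ divides that of $R/\fraka^{[q]}$. When $\fraka$ is the ideal of a smooth point of $\operatorname{Proj}R$, the latter is $q^{\dim R-1}$.
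\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
The implication $(2)\Rightarrow(1)$ is clear. Assume (3). The ring $A$ is a direct summand of the Cox ring of $X$, which is the tensor product of the Cox rings of the factors. The Cox ring of a projective space is a polynomial ring. When $p=2$, the Cox ring of a quadric of odd dimension at least three is
\[
K[u_1,\dots,u_m,v_1,\dots,v_m,z]/(z^2+u_1v_1+\dots+u_mv_m).
\]
The polynomial ring in the square roots of the $u_i$ and $v_i$ is a module-finite extension. It splits, since the quadric is $F$-regular~\cite{HH}. This proves (2).

Assume (1). The ring $A$ is obtained by base change from $\FF_p$, so its form over $\FF_p$ is a pure subring of a regular ring as well. Let $X'=G/P'$ be a flag variety with $P\subseteq P'$. By Lemmas~\ref{lemma:multisection} and~\ref{lemma:minimal}, the Cox ring $R$ of $X'$, over a suitable algebraically closed field, satisfies~\eqref{equation:setup}. By Theorems~\ref{theorem:finite} and~\ref{theorem:cox}, Lemma~\ref{lemma:numerical} applies to $R$ whenever $R$ has an isolated singularity.

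Suppose $P'$ is maximal. After rescaling the grading, $R$ is the homogeneous coordinate ring of the minimal embedding of $X'$, so it has an isolated singularity. Let $n=\dim X'$. If two distinct Schubert varieties $X'_u$ and $X'_v$ had the same dimension $l$, then $X'_u$ would be disjoint from the opposite Schubert variety indexed by $v$, which has dimension $n-l$. The cones over these have dimensions adding up to $n+2$, contradicting Lemma~\ref{lemma:numerical}\,(1). So $X'$ has exactly one Schubert variety of each dimension. By inspection of the root systems, the possibilities, in Bourbaki's numbering, are:
\[
\begin{array}{l|l|c}
\text{type and weight}&X'&\text{degree}\\ \hline
(A_m,\varpi_1),\ (A_m,\varpi_m),\ (C_m,\varpi_1)&\text{projective space}&1\\
(B_m,\varpi_1),\ (G_2,\varpi_1)&\text{quadric of odd dimension}&2\\
(G_2,\varpi_2)&\text{adjoint variety}&18
\end{array}
\]
Here $m\ge2$ in types $B$ and $C$, and $(C_2,\varpi_1)=(B_2,\varpi_2)$. Lemma~\ref{lemma:numerical}\,(2) excludes the last row, and excludes the second row unless $p=2$.

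Now $X$ is a product of flag varieties $X'$ of simple groups, and it remains to show that each has Picard rank one. If one does not, then each of its fundamental weights occurs in the first two rows of the table. Thus $X'$ is either the variety of incident point-hyperplane pairs in $\PP^m$ with $m\ge2$, or the full flag variety of type $B_2$. In either case it has two projections $X'\to X_1$ and $X'\to X_2$. Each is a projective bundle, and the other fundamental weight restricts to $\calO(1)$ on its fibers. Hence $R[1/x_1]$ and $R[1/x_2]$ are localizations of polynomial rings, and translating by $G$ shows that $R$ has an isolated singularity.

The Cox rings of $X_1$ and $X_2$ are $R/\frakp_{\{1\}}$ and $R/\frakp_{\{2\}}$, and $\frakp_{\{1\}}+\frakp_{\{2\}}=\frakm$. Lemma~\ref{lemma:numerical}\,(1) then gives
\[
\dim X_1+\dim X_2\ \le\ \dim X'.
\]
This reads $2m\le2m-1$ in the first case and $6\le4$ in the second, a contradiction.
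\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:main}]
Parts (a) and (b) are cases of Theorem~\ref{theorem:main}, the quadrics in three and four variables being $\PP^1$ and $\PP^1\times\PP^1$.

For (c), del Pezzo surfaces of degree at least $6$ are toric, and normal affine semigroup rings with no nontrivial monomial units are direct summands of polynomial rings~\cite{Hochster}. A del Pezzo surface $X$ of smaller degree is a blowup of $\PP^2$ at four or more points. The lines through one of these points give a fibration $X\to\PP^1$ with three reducible fibers $A_i+B_i$. Let $D$ be a fiber, and let $u_i$ and $v_i$ be the sections defining $A_i$ and $B_i$. Each graded component of
\[
\bigoplus_{(a_1,a_2,a_3,b)\in\ZZ^4}H^0\big(X,\calO_X(a_1A_1+a_2A_2+a_3A_3+bD)\big)
\]
consists of a fixed monomial in the $u_i$ and $v_i$ times forms pulled back from $\PP^1$. After rescaling the sections, this ring is therefore $K[u_i,v_i]/(u_1v_1+u_2v_2+u_3v_3)$. Now use~(b) and Lemma~\ref{lemma:multisection}.

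For (d), let $f\colon Z\to X$ be surjective, with $Z$ a complete toric variety. The normal semigroup ring $\bigoplus_iH^0(Z,f^*\calL^i)$ is a module-finite extension of the $F$-regular ring $A$, so $A$ is a direct summand of it, and Theorem~\ref{theorem:main} applies. Conversely, the module-finite extension used in the proof of $(3)\Rightarrow(2)$ exhibits a quadric of odd dimension in characteristic two as an image of projective space.
\end{proof}

\end{document}
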